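\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cvn}[thm]{Convention}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rapid Decay for Burnside groups and other monsters]{Rapid Decay for free Burnside groups, Tarski monsters and graphical small cancellation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that free Burnside groups of sufficiently large odd exponent have the property of Rapid Decay, and that the same holds for Olshanskii's Tarski monsters. The proof rests on a metric criterion, in which a centre of a triangle is located by successive approximations, with a bounded number of choices per scale.

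We also prove Rapid Decay for all groups with a graphical $C'(1/10)$ presentation, with no sparsity assumption and no bound on the cardinality of overlaps. This extends the theorem of Arzhantseva and Dru\c{t}u on classical $C'(1/10)$ presentations.
\end{abstract}
\maketitle

\section{Introduction}

Free Burnside groups of large exponent, Tarski monsters and groups with expanders in their Cayley graphs are built by imposing infinitely many relations, subject to some form of small cancellation. They are direct limits of hyperbolic groups, and one would like to know which analytic features of hyperbolic groups survive in the limit. This paper concerns the property of Rapid Decay (RD). It was discovered by Haagerup for free groups \cite{Ha} and extended to hyperbolic groups by Jolissaint and de la Harpe \cite{Jo,dlH}. It does not pass to direct limits in general.

Arzhantseva and Dru\c{t}u proved RD for infinitely presented $C'(1/10)$--groups \cite[Theorem 1.1]{AD}. They asked whether it holds for $C'(1/6)$--groups, for free Burnside groups of large odd exponent, for Tarski monsters and for Gromov monsters \cite[Question 1.2]{AD}. The first case is settled. Osin treated $C'(\lambda)$ with $\lambda<1/6$, see \cite[\S3.2]{Sa}, and the result for all $C'(1/6)$--groups is due to Bodart and Osin \cite{BO}. We prove two results, which address the other three cases.

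\subsection{Main technical tool: hulls of geodesics}
A standard way to prove RD is to attach to each pair of points a set of polynomial size, so that the three sets attached to the sides of a triangle have a common point \cite{CR,BM,Sa}. For classical small cancellation groups one takes a geodesic together with the relators that run along it \cite{AD,Sa}, and uses Strebel's list of geodesic triangles. In a Burnside group, relators of all sizes are nested between one another, and no such list is available.

We keep essentially the same sets, which we call \emph{hulls}, but ask less of them. We only show that two sides of a triangle have a common hull point which cuts off a definite fraction of the perimeter (Theorem \ref{thm:hulls} and Lemma \ref{lem:shrink}). After $O(\log r)$ cuts, a triangle of size $r$ has become bounded. Specifying every cutting point would involve $r^{O(\log r)}$ possibilities, which is too many. However, a cutting point is only needed up to the scale at which it is discarded. This reduces the count to a polynomial (Theorem \ref{thm:criterion}).

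\subsection{First result: free Burnside groups and Tarski monsters}
Let $B(m,n)$ denote the free Burnside group of rank $m$ and exponent $n$.

\begin{thm}\label{thm:main}
The following groups have the property of Rapid Decay.
\begin{enumerate}
\item The groups $B(m,n)$, for all finite $m$ and all sufficiently large odd $n$.
\item The Tarski monsters constructed in \cite[\S28]{Ol}, both those of large prime exponent and the torsion-free ones, the auxiliary parameters of the construction being sufficiently small.
\end{enumerate}
The polynomial in the RD inequality depends only on the number of generators.
\end{thm}

To our knowledge, no infinite finitely generated torsion group was known to have RD. The proof applies to every presentation that is aspherical and satisfies a coarse form of Greendlinger's lemma (Definition \ref{def:cg}). Nothing else from Olshanskii's theory is used.

\subsection{Second result: graphical small cancellation}
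In a graphical presentation the relators are labelled finite graphs; see Section \ref{sec:graph} for the definitions.

\begin{thm}\label{thm:graph}
Every finitely generated group with a graphical $C'(1/10)$ presentation has the property of Rapid Decay, with a polynomial that depends only on the number of generators.
\end{thm}

When the graphs are cycles, this is \cite[Theorem 1.1]{AD}. The theorem also covers the Gromov monsters given by Osajda's $C'(\lambda)$ labellings of expanders \cite{Os}, for every $\lambda\le 1/10$. The closest earlier result is due to Alekseev and Finn-Sell \cite[Appendix B]{AF}. They prove RD for sufficiently sparse graphical presentations under a bound on the number of vertices in overlaps, and they construct $C'(1/20)$ examples containing expanders. Theorem \ref{thm:graph} removes both hypotheses. Overlaps may then be trees of exponential size, so we replace counting by operator norm estimates.

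Our results do not cover Gromov's original random monsters \cite{Gro,ADe}, which use geometric rather than graphical small cancellation; see also \cite[Example 5.3]{AFS}. The following remains open.

\begin{qn}
Does RD hold for Gromov's random monsters? For graphical $C'(1/6)$--groups? For free Burnside groups of large even exponent?
\end{qn}

\subsection{Plan of the paper}
Section \ref{sec:rd} collects the analytic lemmas, and Section \ref{sec:graded} the facts on graded presentations. Hulls are constructed in Section \ref{sec:hulls} and used in Section \ref{sec:proof} to prove Theorem \ref{thm:main}. Section \ref{sec:graph}, which depends only on Section \ref{sec:rd}, proves Theorem \ref{thm:graph}. Section \ref{sec:appl} lists some consequences.

\section{Kernels and the Rapid Decay property}\label{sec:rd}

Let $G$ be a group with a finite generating set $S$ and Cayley graph $X$. We write $\dist$ for the word metric and $B(r)$ for the ball of radius $r$ about $1$. Paths are edge paths. A path $p$ has length $|p|$, initial vertex $p_-$ and terminal vertex $p_+$. For each ordered pair of vertices we fix a geodesic $[x,y]$, equivariantly.

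\begin{defn}[Rapid Decay property]
The group $G$ has \emph{property RD} if there is a polynomial $P$ such that $\|\varphi*\psi\|_2\le P(r)\|\varphi\|_2\|\psi\|_2$ for all $\varphi$ supported in $B(r)$ and all $\psi\in\ell^2(G)$.
\end{defn}

Let $G$ act freely on a countable set $Y$. A \emph{kernel} is a $G$--invariant function $f\colon Y^2\to[0,\infty]$, and we put $\|f\|^2=\sum_{Y^2/G}f^2$. For an invariant set $T\subseteq Y^3$, let $\kappa(T)\in[0,\infty]$ be the best constant in the inequality
\[
\sum_{(x,y,z)\in T/G}f_1(x,y)f_2(y,z)f_3(z,x)\le\kappa(T)\,\|f_1\|\|f_2\|\|f_3\|.
\]
By duality, it is also the best constant in $\|f*_Tg\|\le\kappa(T)\|f\|\|g\|$, where
\[
(f*_Tg)(x,z)=\sum_{y:\,(x,y,z)\in T}f(x,y)g(y,z).
\]
The function $\kappa$ is monotone, subadditive and invariant under permutations of the three coordinates. By the Cauchy--Schwarz inequality, the set of triples with two equal entries has $\kappa\le3$.

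The three lemmas below are versions of known arguments. The first is the usual power trick. Let $\Delta_r\subseteq G^3$ be the set of triples with pairwise distances at most $r$.

\begin{lem}\label{lem:power}
If $\kappa(\Delta_r)\le cr^a$ for all integers $r\ge1$, then $G$ has RD, with $P(r)=c(4r)^a$ for $r\ge 1$.
\end{lem}

\begin{proof}
It suffices to consider $\varphi\ge0$ supported in $B(r)$. Put $\varphi_0=\varphi$ and $\varphi_{j+1}=\varphi_j^**\varphi_j$. Then $\varphi_j$ is supported in $B(2^jr)$, so $\|\varphi_{j+1}\|_2\le c(2^{j+1}r)^a\|\varphi_j\|_2^2$. The operator norm of $\varphi$ equals $\lim_j\|\varphi_j\|_2^{2^{-j}}$, which is at most
\[
\|\varphi\|_2\prod_{j\ge0}\bigl(c(2^{j+1}r)^a\bigr)^{2^{-j-1}}=c(4r)^a\|\varphi\|_2.\qedhere
\]
\end{proof}

The second is the relative centroid argument of \cite{DS,Sa}. Suppose that sets $Z(x,y)=Z(y,x)\subseteq Y$ are given equivariantly. We say that a triple $(x_1,x_2,x_3)$ \emph{reduces to} $(y_1,y_2,y_3)$ if $y_i\in Z(x_i,x_j)$ for all $i\ne j$.

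\begin{lem}\label{lem:reduce}
Suppose that $|Z(x,y)|\le N$ for all $x,y$. If every triple of $T$ reduces to a triple of $T'$, then $\kappa(T)\le N^3\kappa(T')$.
\end{lem}

\begin{proof}
Let $F_i(y,y')^2$ be the sum of $f_i(x,x')^2$ over the pairs $(x,x')$ with $y,y'\in Z(x,x')$. Counting orbits of quadruples gives $\|F_i\|\le N\|f_i\|$. Fix $(y_1,y_2,y_3)$. The sum of $f_1(x_1,x_2)f_2(x_2,x_3)f_3(x_3,x_1)$ over all triples that reduce to it is the trace of a product of three matrices. It is at most the product of their Hilbert--Schmidt norms, namely $F_1(y_1,y_2)F_2(y_2,y_3)F_3(y_3,y_1)$. Now sum over $T'/G$.
\end{proof}

The third is the doubling argument used for flat triangles in \cite{RRS,La}.

\begin{lem}\label{lem:double}
Suppose that whenever $(x,y,z)$ and $(x,y',z)$ are in $T$, we have $(y,x,y')\in T'$ and $(y,z,y')\in T''$. Then $\kappa(T)^2\le\kappa(T')\kappa(T'')$.
\end{lem}

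\begin{proof}
Expand $\|f*_Tg\|^2$ as a sum over orbits of quadruples $(x,z,y,y')$, and group the terms according to $(y,y')$. With $f^t$ denoting the transpose,
\[
\|f*_Tg\|^2\le\sum_{Y^2/G}(f^t*_{T'}f)\,(g*_{T''}g^t)\le\kappa(T')\kappa(T'')\|f\|^2\|g\|^2.\qedhere
\]
\end{proof}

\section{Preliminaries on graded small cancellation presentations}\label{sec:graded}

Let $G=\langle S\mid R\rangle$ with $S$ finite. A \emph{contour} is a closed path in $X$ labelled by a relator, considered up to base point and orientation. We fix $\eta=10^{-3}$.

\begin{defn}[Coarse Greendlinger presentation]\label{def:cg}
The presentation is \emph{coarse Greendlinger} if the following three conditions hold.
\begin{itemize}
\item[(G1)] The graph $X$ has girth at least $100$.
\item[(G2)] Let $Q=p_1p_2p_3p_4$ be a closed path made of four geodesics, possibly trivial, which is not null-homotopic in the graph $X$. Then there are a contour $C$, of length $L$, a non-empty set $I\subseteq\{1,2,3,4\}$, subpaths $u_i$ of $p_i$ for $i\in I$, and a decomposition of $C$ into consecutive arcs $c_i$, $i\in I$, in the order of the indices, such that
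\[
\dist\bigl((c_i)_\pm,(u_i)_\pm\bigr)\le\eta L\quad\text{and}\quad|c_i|\le|u_i|+\eta L.
\]
\item[(G3)] The contours are linearly independent in $H_1(X;\Z/2)$.
\end{itemize}
\end{defn}

We use graded diagrams as in \cite{Ol}. By a cell we mean a cell of positive rank. The auxiliary parameters of \cite{Ol} may be taken as small as we wish, at the price of increasing $n$. We need the following facts.

\begin{thm}[Olshanskii \cite{Ol}]\label{thm:olsh}
Let $G$ be one of the groups in Theorem \ref{thm:main}, with its graded presentation from \cite{Ol}.
\begin{enumerate}
\item Every relator has length at least $200$.
\item Consider a reduced disc diagram with at least one cell, whose boundary is divided into at most four sections. It contains a cell $\Pi$, of perimeter $L$, and disjoint contiguity subdiagrams $\Gamma_1,\dots,\Gamma_k$ of $\Pi$ to the sections, with the following properties. All side arcs of the $\Gamma_j$ have length at most $\eta L/2$. If $a_j$ and $b_j$ are the contiguity arcs of $\Gamma_j$, on $\Pi$ and on the section respectively, then
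\[
\sum_j\min\{|a_j|,|b_j|\}\ge(1-\eta/2)L.
\]
\item A reduced spherical diagram has no cells.
\end{enumerate}
\end{thm}

For $B(m,n)$, reduced diagrams are A-maps \cite[Lemma 19.4]{Ol}. The cell $\Pi$ is given by \cite[Corollary 16.1]{Ol}, and the estimates by \cite[Lemmas 15.3 and 15.4]{Ol}; these three results are restated in \cite[\S2]{OS}. Part (3) is \cite[Lemma 18.2]{Ol}. For the Tarski monsters, reduced diagrams are B-maps \cite[Lemma 26.5]{Ol}. Part (2) is then the existence of a $\gamma$--cell together with the contiguity estimates \cite[\S\S21--22]{Ol}, and part (3) is \cite[Lemma 25.1]{Ol}. In this case several $\Gamma_j$ may be attached to the same section.

\begin{cor}\label{cor:cg}
The groups in Theorem \ref{thm:main} have coarse Greendlinger presentations.
\end{cor}

\begin{proof}
A closed path that is not null-homotopic in $X$ bounds a reduced diagram with at least one cell. Hence (G1) follows from (1) and (2).

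For (G2), cancel any backtracking at the corners of $Q$, fill the result by a reduced diagram, and apply (2). Let $C$ be the image of $\partial\Pi$, and let $I$ index the sides that contain some $b_j$. Let $u_i$ be the shortest subpath of $p_i$ containing all the $b_j$ on that side. By planarity, the $a_j$ and the $b_j$ occur in the same cyclic order. Let $c_i$ run from the start of the first $a_j$ attached to $p_i$ to the start of the first $a_j$ attached to the next side in $I$. The gaps between the $a_j$ have total length at most $\eta L/2$, which gives the first inequality in (G2). The displayed inequality in (2) gives the second.

For (G3), let $K$ be obtained from $X$ by attaching one $2$--cell along each contour. Since $K$ is simply connected, $H_2(K;\Z/2)=\pi_2(K)\otimes\Z/2$. So it suffices to show that every spherical diagram defines the zero $2$--cycle in $K$. A non-reduced diagram contains a $j$--pair \cite[\S13]{Ol}. This consists of two cells of rank $j$ whose labels, read from the ends of a simple path $t$, are mutually inverse, the label of $t$ being trivial in rank $j-1$. The two cells map to the same cell of $K$ with opposite orientations. Reduction replaces them by two mirror copies of a diagram of smaller rank for the label of $t$, and these copies also have the same image in $K$. Thus reduction does not change the $2$--cycle. The process terminates, so the cycle is zero by (3).
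\end{proof}

\section{Hulls of geodesics}\label{sec:hulls}

\begin{cvn}
In this section $G$ is given by a coarse Greendlinger presentation. By (G1) and (G3), every contour has length at least $100$.
\end{cvn}

\begin{defn}[Hull]
A contour $C$ \emph{accompanies} a geodesic $p$ if $p$ has two vertices at distance at least $|C|/20$ from each other, both within $\eta|C|$ of $C$. The \emph{hull} $H(p)$ is the set of vertices of $p$ and of all contours that accompany $p$.
\end{defn}

The purpose of this section is to prove the following.

\begin{thm}\label{thm:hulls}
There is an absolute constant $d$ such that, for all geodesics $p$ and $q$:
\begin{itemize}
\item[(H1)] $H(gp)=gH(p)$ for $g\in G$, and $H(p')\subseteq H(p)$ for every subpath $p'$ of $p$;
\item[(H2)] for every $t>0$, the set $H(p)$ is covered by at most $(2+|p|/t)^d$ balls of radius $t$;
\item[(H3)] if $\dist(p_-,q_-)+\dist(p_+,q_+)<\frac35(|p|+|q|)$, then there is $w\in H(p)\cap H(q)$ with $\dist(w,p_+)+\dist(w,q_+)\le|p|+|q|$.
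\end{itemize}
\end{thm}

We first record how a quadrilateral is cut up by the contour in (G2). Since the $c_i$ cover $C$ and the $u_i$ are geodesic,
\begin{equation}\label{eq:u}
\sum_{i\in I}|u_i|\ge(1-4\eta)L,\qquad|u_i|\le(\tfrac12+2\eta)L.
\end{equation}
In particular $|I|\ge2$ and $(1-4\eta)L\le|Q|$. Join the endpoints of each $u_i$ to those of $c_i$ by geodesics. In $H_1(X;\Z/2)$, the path $Q$ is then the sum of $C$ and of closed paths of two kinds.
\begin{itemize}
\item A \emph{strip} is formed by $u_i$, $c_i$ and two connecting geodesics. Its length is at most $2|u_i|+3\eta L$.
\item A \emph{corner loop} is formed by the part of $Q$ between two cyclically consecutive $u_i$ and a connecting path of length at most $2\eta L$. The corner loops have total length at most $|Q|-(1-12\eta)L$.
\end{itemize}

By (G3), for each contour $C$ there is a linear form $\omega_C$ on $H_1(X;\Z/2)$ which equals $1$ on $C$ and $0$ on all other contours.

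\begin{lem}\label{lem:one}
If $Q$ is a closed path with $\omega_C(Q)=1$, then $|Q|\ge(1-4\eta)|C|$.
\end{lem}

\begin{proof}
Take $Q$ shortest. Its subpaths of length at most $|Q|/2$ are geodesic, because a shortcut would split $Q$ into two shorter closed paths. As $|Q|\ge100$, we can divide $Q$ into four geodesics of length at most $|Q|/3$. Let $D$ be the contour given by (G2). All strips and corner loops are shorter than $Q$, so $\omega_C$ vanishes on them. Hence $\omega_C(D)=1$, that is, $D=C$. The claim follows from \eqref{eq:u}.
\end{proof}

\begin{lem}\label{lem:two}
Let $C\ne C'$ be contours of length at least $\ell$, and put $\omega=(\omega_C,\omega_{C'})$. If a closed path $Q$ is made of four paths of length at most $0.49\ell$, then $\omega(Q)\ne(1,1)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:one}, $\omega$ vanishes on closed paths shorter than $0.996\ell$. Let $Q$ be a shortest counterexample. Replacing a side by a geodesic does not change $\omega(Q)$, so the four sides are geodesic. Let $D$ be the contour given by (G2). Its length $L$ is less than $2\ell$. Thus the strips have length at most $0.986\ell$, and $\omega$ vanishes on them. The corner loops have total length at most $|Q|-0.988L\le1.96\ell-0.988L$.

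If $D\in\{C,C'\}$, this total is at most $0.972\ell$. Then $\omega(Q)=\omega(D)\ne(1,1)$, a contradiction.

Hence $\omega(D)=0$. At most one corner loop has length $\ge0.996\ell$, so some corner loop $Q'$ has $\omega(Q')=(1,1)$. It is shorter than $Q$. It consists of subpaths of consecutive sides of $Q$ and a connecting path of length at most $2\eta L$. If at most three sides are involved, then $Q'$ is a smaller counterexample. If all four are involved, then $|I|=2$, and some $u_i$ is longer than $2\eta L$ by \eqref{eq:u}. The part of $p_i$ in $Q'$, together with the connecting path, is then no longer than $p_i$. Again $Q'$ is a smaller counterexample.
\end{proof}

\begin{lem}\label{lem:count}
Let $\ell\ge100$. A geodesic $p$ is accompanied by at most $(1+|p|/(\eta\ell))^2$ contours with length in $[\ell,(1+\eta)\ell]$.
\end{lem}

\begin{proof}
Otherwise, by the pigeonhole principle, two such contours $C\ne C'$ accompany $p$ at pairs of vertices $(a,b)$ and $(a',b')$ with $\dist(a,a'),\dist(b,b')\le\eta\ell$. The points of $C$ nearest to $a$ and $b$ are at least $0.048|C|$ apart. They therefore divide $C$ into two arcs of length at most $0.953\ell$. The same holds for $C'$. Join the division points of $C$ to those of $C'$ by two paths of length at most $0.004\ell$.

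An arc of $C$, an arc of $C'$ and these two paths form a closed path of length at most $1.914\ell$. The four closed paths obtained in this way have homology classes of the form $Q$, $Q+C$, $Q+C'$ and $Q+C+C'$. So $(\omega_C,\omega_{C'})$ equals $(1,1)$ on one of them. That path can be divided into four paths of length at most $0.4785\ell+1\le0.49\ell$, contrary to Lemma \ref{lem:two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hulls}]
Property (H1) is clear.

(H2). Accompanying contours of length at most $t/2$ lie in the $t/2$--neighbourhood of $p$, which is covered by $1+2|p|/t$ balls of radius $t$. Every accompanying contour has length at most $20|p|$, so it is covered by $1+20|p|/t$ such balls. Apply Lemma \ref{lem:count} to the numbers $\ell=(1+\eta)^j\max\{100,t/2\}$, $j\ge 0$, that do not exceed $20|p|$. For these $\ell$ the bound is at most $(1020|p|/\ell)^2$. Summing the geometric series, we find $O((|p|/t)^2)$ accompanying contours longer than $t/2$. Altogether $O((1+|p|/t)^3)$ balls suffice, with an absolute implied constant.

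(H3). Choose a subpath of $p$, from $a$ to $x$, and a subpath of $q$, from $b$ to $y$, both with the induced orientation, so as to minimize
\[
\Phi=\tau-\tfrac35\sigma,\qquad\tau=\dist(a,b)+\dist(x,y),\quad\sigma=\dist(a,x)+\dist(b,y).
\]
By hypothesis $\Phi<0$. It suffices to find $w\in H(p)\cap H(q)$ with $\dist(w,x)+\dist(w,y)\le\sigma$. If the two subpaths meet, a common vertex will do, so assume that they are disjoint.

Form the quadrilateral $Q=p_1p_2p_3p_4$ with vertices $a,x,y,b$, in which $p_1$ and $p_3^{-1}$ are the two subpaths, $p_2=[x,y]$ and $p_4=[b,a]$. If $Q$ were null-homotopic, it would lift to a closed path in a tree. The lifts of $p_1$ and $p_3$ being disjoint, this would force $\tau\ge\sigma$. Hence (G2) applies and gives a contour $C$ of length $L\le2\sigma$. Put $\alpha_i=|u_i|/L$ for $i\in I$ and $\alpha_i=0$ otherwise. By \eqref{eq:u}, $\sum\alpha_i\ge0.996$ and $\alpha_i\le0.502$.

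\smallskip
\emph{Case 1: $\alpha_1,\alpha_3\ge0.05$.} Then $C$ accompanies both $p$ and $q$. Let $w=(c_1)_+$. If $2\in I$, then $w$ is within $\eta L$ of $p_2$, so
\[
\dist(w,x)+\dist(w,y)\le\tau+2\eta L\le\sigma.
\]
If $2\notin I$, then $w$ is within $\eta L$ of both $(u_1)_+$ and $(u_3)_-$. Hence $\dist(w,x)\le|p_1|$ and $\dist(w,y)\le|p_3|$. In both cases $w$ is as required.

\smallskip
\emph{Case 2: $\min\{\alpha_1,\alpha_3\}<0.05$.} We show that this contradicts the choice of the subpaths. That choice is symmetric under exchanging $p$ and $q$, and under reversing both. So assume $\alpha_3<0.05$, whence $\alpha_2+\alpha_4\ge0.444$, and assume $2\in I$.

Suppose that $4\in I$. Join $a$ to $x$, and $y$ to $b$, using the parts of $p_2,p_4$ outside $u_2,u_4$, four connecting geodesics, and the arcs $c_1,c_3$ when they are present. This gives
\[
\sigma\le\tau+(\alpha_1+\alpha_3-\alpha_2-\alpha_4+6\eta)L\le\tau+0.114L.
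\]
Since $\tau\ge0.444L$, we get $\sigma\le1.3\tau$, which contradicts $\Phi<0$.

Suppose that $4\notin I$. Then $\alpha_1,\alpha_2\ge0.444$. Put $x'=(u_1)_-$ and $e=\dist(x,(u_2)_-)$. Passing along $c_3$, if it is present, we obtain
\[
\dist(x',y)\le|p_2|-e-(\alpha_2-\alpha_3-3\eta)L\le\dist(x,y)-e-0.391L.
\]
Passing along $u_1$, we obtain $\dist(x',x)\le e+(\alpha_1+2\eta)L\le e+0.504L$. Replacing $x$ by $x'$ therefore changes $\Phi$ by at most
\[
-e-0.391L+\tfrac35(e+0.504L)<0,
\]
which contradicts minimality.
\end{proof}

\section{Proof of the Rapid Decay property for groups with hulls}\label{sec:proof}

Theorem \ref{thm:main} follows from Corollary \ref{cor:cg}, Theorem \ref{thm:hulls} and the next criterion, in which no presentation is involved.

\begin{thm}\label{thm:criterion}
Let $G$ be generated by a finite set $S$. Suppose that each geodesic $p$ of the Cayley graph is assigned a set of vertices $H(p)$, and that \textup{(H1)}, \textup{(H2)} and \textup{(H3)} hold for some $d$. Then $G$ has RD, with a polynomial that depends only on $d$ and $|S|$.
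\end{thm}

Fix $\eps=10^{-3}$. The \emph{perimeter} of a triple is the sum of its three distances. We first show that a triple can be shrunk using only approximate knowledge of its vertices.

\begin{lem}\label{lem:shrink}
Let $s\ge1000$, and let $(x_1,x_2,x_3)$ have perimeter in $((1-\eps)s,s]$. For $i\ne j$, let $x_{ij}$ be a vertex within $\eps s$ of $x_i$. Then there are an index $i$ and a vertex
\[
w\in\bigcap_{j\ne i}H([x_{ij},x_{ji}])
\]
such that replacing $x_i$ by $w$ gives a triple of perimeter at most $(1-\eps)s$.
\end{lem}

\begin{proof}
Say $\dist(x_1,x_2)$ is the smallest of the three distances, and let $\sigma$ be the sum of the other two. Then $\sigma\ge0.66s$, $\dist(x_1,x_2)\le\sigma/2$ and $\dist(x_1,x_3)\ge\sigma/3$. Put $h=\lceil s/100\rceil\le0.011s$. Let $p$ be $[x_{31},x_{13}]$ with its first $h$ edges removed, and let $q=[x_{32},x_{23}]$. Then $|p|+|q|$ differs from $\sigma-h$ by at most $4\eps s$. Hence
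\[
\dist(p_-,q_-)+\dist(p_+,q_+)\le\tfrac12\sigma+0.015s<\tfrac35(\sigma-0.015s)\le\tfrac35(|p|+|q|).
\]
The vertex $w$ given by (H3) lies in the two required hulls, by (H1). It satisfies
\[
\dist(w,x_1)+\dist(w,x_2)\le\sigma-h+6\eps s\le\sigma-\eps s.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Fix $r\ge1$ and put $s_k=3r(1-\eps)^k$. Let $K\ge 0$ be the least integer with $s_K<1000$. Then $K\le1+\eps^{-1}\log(3r)$.

\smallskip
\emph{Step 1: nested approximations.} Let $p$ be a geodesic and let $l\le K$. By (H2) there is a map $\psi_l^p\colon H(p)\to H(p)$ which moves points by at most $\eps^2s_l$ and takes at most $(2+2|p|/(\eps^2s_l))^d$ values. Since $G$ acts freely on geodesics, we may choose these maps equivariantly. Put
\[
\phi_l^p=\psi_l^p\circ\psi_{l+1}^p\circ\dots\circ\psi_K^p,\qquad M=(5\eps^{-2})^d.
\]
These maps have three properties:
\begin{itemize}
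\item[(a)] $\phi_l^p$ moves points by at most $\eps^2\sum_{j\ge l}s_j=\eps s_l$;
\item[(b)] for a given $p$, the point $\phi_l^p(w)$ determines $\phi_{l'}^p(w)$ for all $l'\le l$;
\item[(c)] if $|p|\le s_k$ and $k<l$, then $\phi_l^p$ takes at most $M^{l-k}$ values.
\end{itemize}

\smallskip
\emph{Step 2: the shrinking process.} Let $(x_1,x_2,x_3)\in\Delta_r$. For $0\le k\le K$ we construct a triple $(x_1^k,x_2^k,x_3^k)$ of perimeter at most $s_k$, and vertices $x_{ij}^k$ within $\eps s_k$ of $x_i^k$. We start with $x_{ij}^0=x_i^0=x_i$.

Move number $k$ leads from stage $k$ to stage $k+1$. If the perimeter is already at most $s_{k+1}$, the triple is kept. Otherwise Lemma \ref{lem:shrink}, applied with $s=s_k$ to the $x_i^k$ and $x_{ij}^k$, replaces one vertex by a point $w$.

The approximations are defined as follows. If the $i$-th vertex has not been replaced before stage $l$, then $x_{ij}^l=x_i$. If it was last replaced at move $k<l$, by the point $w$, then
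\[
x_{ij}^l=\phi_l^p(w),\qquad\text{where }p=[x_{ij}^k,x_{ji}^k].
\]
By (a), these vertices have the required accuracy. Note also that $|p|\le s_k/2+2\eps s_k\le s_k$.

\smallskip
\emph{Step 3: counting.} Fix $i\ne j$ and the two points $x_i,x_j$. We claim that $x_{ij}^K$ takes at most $4^KM^{2K}$ values, as the third point and all choices in the process vary.

First fix the \emph{schedule}, which records the vertex replaced at each move, if there is one. There are at most $4^K$ schedules. Consider a move $k$ which replaces the $i$-th vertex by $w$. Let $l(k)$ be the number of the next move that replaces this vertex, or $K$ if there is none. Call $x_{ij}^{l(k)}=\phi_{l(k)}^p(w)$ the \emph{record} of move $k$. For moves that replace the $j$-th vertex, define $l(k)$ and the record $x_{ji}^{l(k)}$ in the same way.

By (b) and induction on $k$, the records of the moves before move $k$ determine $x_{ij}^l$ and $x_{ji}^l$ for all $l\le k$. In particular they determine the geodesic $p$ used in the record of move $k$. By (c), that record then has at most $M^{l(k)-k}$ possible values. The numbers $l(k)-k$ add up to at most $K$ for each of the two vertices. So there are at most $M^{2K}$ sequences of records, and each of them determines $x_{ij}^K$. This proves the claim.

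\smallskip
\emph{Step 4: conclusion.} Let $Z(x,y)$ be the set of all points $x_1^K$ produced by all processes that start from a triple of $\Delta_r$ having $x$ and $y$ in two of its three positions. This assignment is symmetric and equivariant. Since $\dist(x_1^K,x_{ij}^K)\le1001$, Step 3 gives
\[
|Z(x,y)|\le6\cdot4^KM^{2K}|B(1001)|,
\]
which is bounded by a polynomial in $r$. Every triple of $\Delta_r$ reduces to a triple $(x_1^K,x_1^K,x_1^K)$. Lemmas \ref{lem:reduce} and \ref{lem:power} complete the proof.
\end{proof}

\section{Rapid Decay for graphical small cancellation groups}\label{sec:graph}

\subsection{Graphical presentations}
Let $\Theta=\bigsqcup_i\Theta_i$ be a disjoint union of finite connected graphs, each containing a cycle. Its edges are oriented and labelled by a finite set $S$, in such a way that reduced paths have reduced labels. We write $g(\cdot)$ for girth. A \emph{piece} is a reduced word that labels two different paths in $\Theta$.

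\begin{defn}[Graphical $C'(\lambda)$--condition, as in \cite{Os}]
The labelled graph $\Theta$ satisfies $C'(\lambda)$ if every piece read in $\Theta_i$ is shorter than $\lambda g(\Theta_i)$, for all $i$. The group it presents is $\langle S\mid\text{labels of closed paths in }\Theta\rangle$.
\end{defn}

In this section $G$ is presented by a graph $\Theta$ satisfying $C'(1/10)$. Every label-preserving map $\Theta_i\to X$ is an isometric embedding with convex image \cite[\S2]{GS}. We call these images \emph{relator graphs}. An \emph{object} is a relator graph or a vertex of $X$. The label of a cycle is not a piece, so $G$ acts freely on objects. A reduced path contained in two distinct relator graphs $A,B$ is labelled by a piece. Hence $A\cap B$ is empty or is a tree of diameter less than $\min\{g(A),g(B)\}/10$.

By \cite[\S7]{OP}, the nerve of the family of relator graphs is a flag complex without induced $4$--cycles. This gives the following two facts, the cases involving vertices being trivial.
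\begin{itemize}
\item[(N1)] Finitely many objects that meet pairwise have a common vertex.
\item[(N2)] If $A,C$ are disjoint objects and each of $B,B'$ meets both, then $B$ meets $B'$.
\end{itemize}

For a geodesic $p$, let $O(p)$ consist of the vertices of $p$ and the relator graphs $A$ for which the subpath $p\cap A$ has length at least $g(A)/10$. Such a subpath determines $A$, so $|O(p)|\le(|p|+1)^2$.

\begin{lem}\label{lem:triangle}
Consider a geodesic triangle with vertices $x_i$ and sides $p_{ij}=p_{ji}$. There are objects $A_1,A_2,A_3$, with $A_i\in O(p_{ij})$ for all $j\ne i$, one of which meets the other two.
\end{lem}

\begin{proof}
Replace each $x_i$ by a common vertex of the two sides at $x_i$, so as to minimize the perimeter. If the three new vertices coincide, we are done. Otherwise they span a simple triangle. It bounds a disc diagram whose faces map to simple closed paths in relator graphs and whose interior arcs are pieces \cite{Gru}, \cite[\S2]{GS}. Strebel's classification \cite[Theorem 43]{St} applies to this diagram. Pieces being shorter than $1/8$ of a face, only the shapes listed in \cite[Theorem 3.5]{AD} occur. In each of them, every face has at most three interior arcs.

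Thus more than $7/10$ of the boundary of a face $\Pi$ lies on the sides. At most one half of it lies on any one side, so two of the sides contain more than $1/10$ each. By convexity, the relator graph $A(\Pi)$ of $\Pi$ belongs to $O(p)$ for both of these sides $p$. Give $\Pi$ the colour $i$, where $x_i$ is their common vertex.

Suppose that no face of any colour $i$ touches the side opposite to $x_i$. By the Knaster--Kuratowski--Mazurkiewicz lemma, three faces of distinct colours have a common point. Their relator graphs are as required.

Otherwise some face $\Pi$, say of colour $1$, touches all three sides. Put $A_1=A(\Pi)$. If $x_2\in\Pi$, put $A_2=x_2$. If not, $\Pi$ cuts off a subdiagram containing $x_2$, whose faces have no edges on $p_{13}$ and so have colour $2$. One of them touches $\Pi$, and we take its relator graph as $A_2$. Choose $A_3$ in the same way.
\end{proof}

\subsection{Link triples}
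\begin{cvn}
Fix an integer $\rho\ge1$. From now on we consider only the set $Y$ of objects that are vertices or relator graphs of girth at most $\rho$. We write $a\lesssim b$ if $a\le P(\rho)b$ for a polynomial $P$ depending only on $|S|$.
\end{cvn}

A vertex in a component of $\Theta$ of girth at most $\rho$ is determined by any reduced word of length $\rho$ read from it. So these components have at most $(2|S|)^\rho$ vertices in total. In particular $Y/G$ is finite, and each object meets finitely many others.

\begin{notation}
A \emph{link triple} is a triple of objects $(B;A,C)$ in which $B$ meets both $A$ and $C$. We distinguish four sets of link triples:
\begin{itemize}
\item $T_0$, where $A$ and $C$ are vertices;
\item $T_1$, where $A$ is a vertex;
\item $T_2$, where $A$ and $C$ are disjoint;
\item $T_3$, where $A$ meets $C$.
\end{itemize}
Put $\kappa_j=\kappa(T_j)$. These numbers are finite, because each $T_j/G$ is finite.
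\end{notation}

\begin{prop}\label{prop:link}
We have $\kappa_j\lesssim1$ for $j=0,1,2,3$.
\end{prop}

The proof takes three lemmas. Let $A,C$ be disjoint objects that meet a relator graph $B$. A \emph{bridge} from $A$ to $C$ in $B$ is a reduced path in $B$ from $A$ to $C$, shorter than $3g(B)/10$, with no interior vertex in $A\cup C$.

\begin{lem}\label{lem:bridge}
There is at most one bridge from $A$ to $C$, even if $B$ is allowed to vary. If $B$ contains no such bridge shorter than $g(B)/10$, then $B$ is the only object that meets both $A$ and $C$.
\end{lem}

\begin{proof}
Two distinct bridges in $B$, joined by paths in the trees $A\cap B$ and $C\cap B$, would form a homotopically non-trivial closed path shorter than $g(B)$. So each $B$ contains at most one bridge. Suppose that $B'\ne B$ also meets $A$ and $C$. By (N2) and (N1), the tree $B\cap B'$ meets both $A$ and $C$. It therefore contains a path shorter than $g(B)/10$ which is a bridge both in $B$ and in $B'$. Both statements follow.
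\end{proof}

Let $Z(A,C)$ consist of $A$ and $C$ and, if they are disjoint, of the following as well: the vertices of the bridge, if there is one, and the object meeting both, if there is exactly one. Then $|Z(A,C)|\le\rho+4$. In this subsection, reduction of triples refers to these sets.

Call a link triple $(B;A,C)$ \emph{short} if $B$ is a relator graph different from $A$ and $C$, and either $A$ meets $C$ or $B$ contains a bridge between them shorter than $g(B)/10$. By Lemma \ref{lem:bridge}, a triple of $T_1\cup T_2$ that is not short has two equal entries or reduces to $(B,B,B)$. So these triples form a set with $\kappa\lesssim1$.

\begin{lem}\label{lem:tree}
Let $(B;A,C)$ and $(B;A',C)$ be short, and suppose that each of $A,A'$ is a vertex or is disjoint from $C$. Then $(C,A,A')$ reduces to a permutation of a triple in $T_1$. This triple can be taken in $T_0$ if $A$ and $A'$ are vertices, and with three equal entries if $C$ is a vertex too.
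\end{lem}

\begin{proof}
Let $\beta$ be the bridge from $C$ to $A$, or the trivial path at $A$ if $A$ is a vertex of $C$. Define $\beta'$ likewise, and put $v=\beta_-$ and $v'=\beta'_-$. Let $U$ be the union of $\beta$, $\beta'$, $A\cap B$, $A'\cap B$ and $C\cap B$. Every point of $U$ is joined to $v$ in $U$ by a path shorter than $3g(B)/10$, so $U$ is a tree. By (N1), $A$ and $A'$ are disjoint exactly when $A\cap B$ and $A'\cap B$ are. In that case the shortest path between them in $U$ is their bridge.

Suppose that $v\ne v'$, so that $C$ is not a vertex. In $U$, the subtrees $A\cap B$ and $A'\cap B$ project to the points $v$ and $v'$ of $C\cap B$. Hence they are disjoint, and their bridge contains $v$ and $v'$. The triple reduces to $(C;v,v')\in T_0$.

Suppose that $v=v'$, and let $w$ be the last common vertex of $\beta$ and $\beta'$. If $w\notin A\cup A'$, then $w$ separates $A\cap B$ from $A'\cap B$ in $U$, and the triple reduces to $(w,w,w)$. Otherwise, say $w\in A$. If $A$ meets $A'$, the triple reduces to $(w,A,A')$, a permutation of $(A;w,A')\in T_1$. If not, $\beta'$ contains the bridge from $A$ to $A'$. With $w'$ the initial vertex of that bridge, the triple reduces to $(w,A,w')$, a permutation of $(A;w,w')\in T_0$. When $A$ and $A'$ are vertices, the last two triples equal $(w,w,w)$.
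\end{proof}

Doubling one entry of a triple in $T_3$ may give triples in $T_3$ again, so Lemma \ref{lem:double} does not bound $\kappa_3$. We use a long product instead.

\begin{lem}\label{lem:clique}
We have $\kappa_3\lesssim\kappa_1+\kappa_2$.
\end{lem}

\begin{proof}
For a kernel $f$ and an object $B$, let $f_B$ be the matrix $(f(A,C))$, indexed by the objects that meet $B$. If $f$ is supported on pairs that meet, the sum defining $\kappa_3$, with $f_2=f$, equals
\[
\sum_{B\in Y/G}\langle f_1(B,\cdot),f_B\,f_3(\cdot,B)\rangle.
\]
Hence $\kappa_3$ is the supremum of the operator norms $\|f_B\|$, over all $B$ and all such $f$ with $\|f\|=1$. In the same way, $\|h_B\|\le\kappa_2\|h\|$ if $h$ is supported on disjoint pairs. Also $\|f_o\|\le\kappa_1\|f\|$ for a vertex $o$, since a link triple $(o;A,C)$ is a permutation of $(A;o,C)\in T_1$.

Fix $B$ and such an $f$ with $\|f\|=1$, and put $k=2\rho$. The matrix $(f_B^tf_B)^\rho$ has norm $\|f_B\|^k$. Its entries are sums of non-negative weights of sequences $A_0,\dots,A_k$ of objects meeting $B$, in which consecutive terms meet. We divide these sequences into two classes.

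If the terms of a sequence meet pairwise, they contain a common vertex $o\in B$, by (N1). The contribution of these sequences is bounded entrywise by $\sum_{o\in B}(f_o^tf_o)^\rho$. This matrix has norm at most $(2|S|)^\rho\kappa_1^k$.

For any other sequence, choose $i<j$ with $A_i\cap A_j=\emptyset$ and $j-i$ minimal. Then $j-i\ge2$, and $A_i,\dots,A_{j-1}$ meet pairwise. Fix $i$ and $j$, and sum over $A_{i+1},\dots,A_{j-1}$. The result is at most $h(A_i,A_j)$, where the kernel $h$ is built from $j-i$ copies of $f$ or $f^t$: first by $j-i-2$ products $*_{T_3}$, then by one product over triples whose middle entry meets two disjoint outer entries. So $h$ is supported on disjoint pairs and $\|h\|\le\kappa_2\kappa_3^{j-i-2}$. Hence $\|h_B\|\le\kappa_2^2\kappa_3^{j-i-2}$. The remaining $k-(j-i)$ factors have norm at most $\kappa_3$ each.

Adding the contributions and taking the supremum over $f$ and $B$, we obtain
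\[
\kappa_3^k\le(2|S|)^\rho\kappa_1^k+k^2\kappa_2^2\kappa_3^{k-2}.
\]
One of the two terms on the right is at least $\kappa_3^k/2$. Therefore $\kappa_3\le2|S|^{1/2}\kappa_1$ or $\kappa_3\le2k\kappa_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:link}]
For $j=0,1,2$, apply Lemma \ref{lem:double} to the short triples $(B;A,C)$ of $T_j$, doubling the entry $A$. The triple $(B;A,A')$ lies in $T_0$ when $j\le1$, and in $T_2\cup T_3$ when $j=2$. The triple $(C,A,A')$ is handled by Lemmas \ref{lem:tree} and \ref{lem:reduce}. Adding the triples that are not short, we get
\[
\kappa_0\lesssim1+\kappa_0^{1/2},\qquad\kappa_1\lesssim1+\kappa_0,\qquad\kappa_2\lesssim1+\bigl((\kappa_2+\kappa_3)\kappa_1\bigr)^{1/2}.
\]
Since $\kappa_0$ is finite, the first two estimates give $\kappa_0,\kappa_1\lesssim1$. By Lemma \ref{lem:clique}, the third then becomes $\kappa_2\lesssim1+\kappa_2^{1/2}$. Since $\kappa_2$ is finite, $\kappa_2\lesssim1$, and so $\kappa_3\lesssim1$.
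\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
Given $r\ge1$, take $\rho=10r$. To vertices $x,y$ at distance at most $r$, assign the set $O([x,y])\cup O([y,x])\subseteq Y$, which has at most $2(r+1)^2$ elements. To all other pairs assign the empty set. By Lemma \ref{lem:triangle}, with respect to these sets every triple of $\Delta_r$ reduces to a permutation of a triple in $T_2\cup T_3$. By Lemma \ref{lem:reduce} and Proposition \ref{prop:link}, $\kappa(\Delta_r)$ is bounded by a polynomial in $r$ that depends only on $|S|$. Now apply Lemma \ref{lem:power}.
\end{proof}

\section{Applications of the Rapid Decay property}\label{sec:appl}

\subsection{Product sets}
Sapir observed that RD forces product sets to be almost as large as possible \cite[\S4]{Sa}. For Burnside groups this gives an estimate that is uniform in the exponent.

\begin{cor}
For every $m$ there is a polynomial $P$ with the following property. If $n$ is a sufficiently large odd integer, and $E,F\subseteq B(m,n)$ are finite sets with $E$ contained in the ball of radius $r$, then $|EF|\ge|E||F|/P(r)^2$.
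\end{cor}

\begin{proof}
By the Cauchy--Schwarz inequality and Theorem \ref{thm:main},
\[
|E|^2|F|^2\le|EF|\,\|1_E*1_F\|_2^2\le|EF|\,P(r)^2|E||F|.\qedhere
\]
\end{proof}

\subsection{Operator growth series}
In a group with RD, the radius of convergence of the operator growth series is the square root of that of the spherical growth series \cite{GN}. This identity therefore holds for all the groups in Theorems \ref{thm:main} and \ref{thm:graph}, which extends the corresponding corollary in \cite{AD}.

\subsection{The Baum--Connes conjecture}
Alekseev and Finn-Sell prove the Baum--Connes conjecture without coefficients for lacunary hyperbolic groups that have RD and fast-growing injectivity radii \cite{AF}. By Theorem \ref{thm:graph}, the RD hypothesis is automatic for graphical $C'(1/10)$--groups.

\begin{cor}
A finitely generated graphical $C'(1/10)$--group that is lacunary hyperbolic with fast-growing injectivity radii, in the sense of \cite{AF}, satisfies the Baum--Connes conjecture without coefficients.
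\end{cor}

\begin{thebibliography}{RRS}

\bibitem[AF]{AF} V. Alekseev and M. Finn-Sell, \emph{Controlled analytic properties and the Baum--Connes conjecture}, arXiv:2611.36244.

\bibitem[ADe]{ADe} G. Arzhantseva and T. Delzant, \emph{Examples of random groups}, preprint, 2008.

\bibitem[AD]{AD} G. Arzhantseva and C. Dru\c{t}u, \emph{Geometry of infinitely presented small cancellation groups, Rapid Decay and quasi-homomorphisms}, arXiv:1212.5280.

\bibitem[AFS]{AFS} G. Arzhantseva and M. Finn-Sell, \emph{Lacunary hyperbolic groups with fast injectivity radius growth and enough loxodromic elements are selfless}, arXiv:2606.20456.

\bibitem[BM]{BM} J. Behrstock and Y. Minsky, \emph{Centroids and the rapid decay property in mapping class groups}, J. London Math. Soc. \textbf{84} (2011).

\bibitem[BO]{BO} C. Bodart and D. Osin, \emph{Finitely presented groups with transcendental spectral radius}, Groups Geom. Dyn. (2026).

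\bibitem[CR]{CR} I. Chatterji and K. Ruane, \emph{Some geometric groups with rapid decay}, Geom. Funct. Anal. \textbf{15} (2005).

\bibitem[DS]{DS} C. Dru\c{t}u and M. Sapir, \emph{Relatively hyperbolic groups with rapid decay property}, Int. Math. Res. Not. (2005).

\bibitem[GN]{GN} R. Grigorchuk and T. Nagnibeda, \emph{Complete growth functions of hyperbolic groups}, Invent. Math. \textbf{130} (1997).

\bibitem[Gro]{Gro} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003).

\bibitem[Gru]{Gru} D. Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem[GS]{GS} D. Gruber and A. Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem[Ha]{Ha} U. Haagerup, \emph{An example of a nonnuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979).

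\bibitem[dlH]{dlH} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris \textbf{307} (1988).

\bibitem[Jo]{Jo} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990).

\bibitem[La]{La} V. Lafforgue, \emph{A proof of property (RD) for cocompact lattices of $SL(3,\mathbb R)$ and $SL(3,\mathbb C)$}, J. Lie Theory \textbf{10} (2000).

\bibitem[Ol]{Ol} A. Yu. Olshanskii, \emph{Geometry of defining relations in groups}, Kluwer, 1991.

\bibitem[OS]{OS} A. Yu. Olshanskii and M. Sapir, \emph{Non-amenable finitely presented torsion-by-cyclic groups}, Publ. Math. IH\'ES \textbf{96} (2003).

\bibitem[Os]{Os} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020).

\bibitem[OP]{OP} D. Osajda and T. Prytu{\l}a, \emph{Classifying spaces for families of subgroups for systolic groups}, Groups Geom. Dyn. \textbf{12} (2018).

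\bibitem[RRS]{RRS} J. Ramagge, G. Robertson and T. Steger, \emph{A Haagerup inequality for $\tilde A_1\times\tilde A_1$ and $\tilde A_2$ buildings}, Geom. Funct. Anal. \textbf{8} (1998).

\bibitem[Sa]{Sa} M. Sapir, \emph{The Rapid Decay property and centroids in groups}, J. Topol. Anal. \textbf{7} (2015); arXiv:1405.0757.

\bibitem[St]{St} R. Strebel, \emph{Small cancellation groups}, appendix to \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov} (\'E. Ghys and P. de la Harpe, eds.), Birkh\"auser, 1990.

\end{thebibliography}

\end{document}
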